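\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\B}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\minH}{\mathbf{H}_\infty}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\adv}{\operatorname{adv}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\SExt}{\mathsf{SExt}}
\newcommand{\TExt}{\mathsf{2Ext}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\Win}{\mathsf{Win}}
\newcommand{\Rows}{\mathsf{Rows}}
\newcommand{\Par}{\mathsf{Par}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}

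\title{Nearly-Linear Time Two-Source Extractors\\ for Polylogarithmic Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Explicit two-source extractors for polylogarithmic min-entropy have been known since the work of Chattopadhyay and Zuckerman, but their running time is a large polynomial. The two-source extractors known to run in nearly-linear time need one of the sources to have min-entropy rate close to $1/2$.

We construct a two-source extractor for $n$-bit sources of min-entropy $\polylog(n)$ that runs in time $n\cdot\polylog(n)$ and outputs almost all the entropy of one source. Its statistical error is $1/\polylog(n)$, and this error is multiplicative: no event becomes more than $1+o(1)$ times as likely as under the uniform distribution, up to a negligible additive term. In particular, the same function is a negligible-error condenser with entropy gap $o(1)$.

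We obtain similar results for sumset, affine and small-space sources, and a three-source extractor with negligible error, all in nearly-linear time. We also get Ramsey graphs on $N$ vertices with no homogeneous set of size $2^{\poly(\log\log N)}$ whose adjacency is decided in time $\Ot(\log N)$.
\end{abstract}

\section{Introduction}

A two-source extractor, introduced by Chor and Goldreich~\cite{CG88}, is a function $\TExt\colon\B^n\times\B^n\to\B^m$ whose output is close to uniform whenever its inputs are independent and each has min-entropy at least $k$. It produces random bits without access to any uniform seed. An extractor with one output bit also gives a bipartite Ramsey graph.

The inner product function works for $k>n/2$~\cite{CG88}. Bourgain~\cite{Bou05} went slightly below $n/2$, and Lewko~\cite{Lew19} reached $0.45n$. Raz~\cite{Raz05} allowed one source to have logarithmic min-entropy if the other has rate above $1/2$. Chattopadhyay and Zuckerman~\cite{CZ19} then handled $k=\polylog(n)$ for both sources, and a sequence of works including~\cite{BDT17} led to Li's extractor for $k=O(\log n)$ with constant error~\cite{Li23}.

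The constructions for low entropy are slow. They compute a table with polynomially many rows, each row being a function of the whole input, and then apply a resilient function to the table. Even when the number of rows is close to $n$, evaluating them one at a time takes nearly quadratic time.

Foreman, Wooltorton, Milner and Curchod~\cite{FWMC25} point out that quadratic time is already prohibitive at the input lengths used in quantum cryptography, and they single out the running time of modern two-source extractors as an outstanding challenge. They give a nearly-linear time version of Raz's extractor, which still needs a source of rate above $1/2$. This leaves the following question.

\begin{quote}\em
Is there a two-source extractor for polylogarithmic min-entropy that can be evaluated in nearly-linear time?
\end{quote}

\subsection{Our Contributions}

We show that there is. Our guarantee is stronger than closeness in statistical distance. Call a random variable $W$ over $\B^m$ \emph{$(\eps,\eta)$-uniform} if
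\[
\Pr[W\in T]\le(1+\eps)\frac{|T|}{2^m}+\eta\qquad\text{for every }T\subseteq\B^m .
\]
Such a $W$ is $(\eps+\eta)$-close to uniform. It is also $\eta$-close to having min-entropy $m-\log(1+\eps)$, because the total mass by which its probabilities exceed $(1+\eps)2^{-m}$ is at most $\eta$.

\paragraph{Two independent sources.}
\begin{thmintro}\label{thm:two}
For every constant $\beta>0$ there is a constant $C$ such that the following holds. Let $n\ge2$, $0<\eta\le\eps\le1/2$ and $\log^C(n/\eta)\le k\le n$. There is a function $\TExt\colon\B^n\times\B^n\to\B^m$ with $m\ge(1-\beta)k$, computable in time
\[
n\cdot\left(\frac{\log(n/\eta)}{\eps}\right)^{C},
\]
such that $\TExt(X,Y)$ is $(\eps,\eta)$-uniform for all independent $(n,k)$-sources $X$ and $Y$.
\end{thmintro}

For any $\eps=1/\polylog(n)$ and $\eta=2^{-\polylog(n)}$, the entropy requirement is $\polylog(n)$ and the time is $\Ot(n)$. This time is optimal up to the polylogarithmic factor: an algorithm that reads at most $n-k$ bits of some input is constant on a pair of $(n,k)$-sources. Taking $\eps=\eta=n^{-\gamma}$ gives polynomially small error in time $n^{1+O(\gamma)}$.

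Theorem~\ref{thm:two} also gives a condenser with negligible error $\eta$ and entropy gap $O(\eps)=o(1)$. The best previous gap we know of for polylogarithmic entropy, even in polynomial time, is $o(\log(1/\eta))$~\cite{BCDT19}. As a consequence, the output can replace a uniform key in any application where the adversary's success probability must be negligible, such as message authentication.

\paragraph{Sumset sources.}
Theorem~\ref{thm:two} follows from a result about the bitwise XOR of two sources.

\begin{thmintro}\label{thm:sum}
There is a constant $C$ such that the following holds. Let $n\ge2$, $m\ge1$, $0<\eta\le\eps\le1/2$, and put $L=m+\lceil\log(n/\eta)\rceil$. There is a function $\Ext\colon\B^n\to\B^m$, computable in time $n\cdot(L/\eps)^C$, such that for every $(n,L^C)$-source $A$, the output $\Ext(A+b)$ is $(\eps,\eta)$-uniform for all but at most $2^{L^C}$ strings $b\in\B^n$.

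In particular, $\Ext(A+B)$ is $(\eps,2\eta)$-uniform whenever $B$ is independent of $A$ and has min-entropy at least $L^C+\log(1/\eta)$.
\end{thmintro}

Affine sources and interleavings of two independent sources are sumset sources, so Theorem~\ref{thm:sum} applies to them directly. It also covers space-$s$ sources of min-entropy $2s+\polylog(n)$, by the reduction of Chattopadhyay and Liao~\cite{CL22}.

\paragraph{Three sources and Ramsey graphs.}
With a third source the statistical error itself becomes negligible. Li~\cite{Li15} achieved this in polynomial time.

\begin{corintro}\label{cor:three}
For every constant $\beta>0$ there is a constant $C$ such that, for $n\ge2$, $0<\eta\le1/2$ and $\log^C(n/\eta)\le k\le n$, there is an extractor for three independent $(n,k)$-sources with error $\eta$, output length at least $(1-\beta)k$, and running time $n\log^C(n/\eta)$.
\end{corintro}

\begin{corintro}\label{cor:ramsey}
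For every $N=2^n$ there is a Cayley graph on $\F_2^n$ with no clique or independent set of size $2^{\poly(\log\log N)}$, in which adjacency is decided in time $\Ot(\log N)$.
\end{corintro}

For comparison, the Frankl--Wilson graph~\cite{FW81} has a very fast adjacency test, but its bound on homogeneous sets is $2^{\Ot(\sqrt{\log N})}$.

\subsection{Other Related Work}

Recent work has lowered the entropy needed for negligible \emph{statistical} error. Li~\cite{Li26} treats every constant entropy rate, and Doron and Goodman~\cite{DG26} reach $k=n^{1-\Omega(1)}$ with error $2^{-n^{\Omega(1)}}$. These results are incomparable to ours, having much smaller statistical error and much higher entropy. The multiplicative notion of error comes from work on samplable sources~\cite{AASY16}.

Doron and Ribeiro~\cite{DR24} construct nearly-linear time \emph{seeded} extractors with short seeds. Among other things, they evaluate the Reed--Solomon condenser of Guruswami, Umans and Vadhan~\cite{GUV09} on a given seed by fast multipoint evaluation. We evaluate the same condenser on all of its seeds at once, and we use their extractor to increase our output length.

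Our reduction to a table of rows follows the framework of~\cite{CZ19} and its adaptation to sumsets in~\cite{CL22}. From the latter we take the use of linear samplers, of row indices as advice, and of a short linear hash of the input as the seed of a correlation breaker. Balls-and-bins arguments in this area go back to Feige's lightest-bin protocol~\cite{Fei99}, which is used in~\cite{Li15}. Fooling conjunctions by truncated inclusion--exclusion goes back to~\cite{EGLNV92}.

\subsection{Technical Overview}

We map the input to $D=\Ot(n)$ short rows, most of which are good, and then combine the rows. Both steps must cost only $\polylog(n)$ time per row.

\paragraph{Computing all rows together.}
View the input $x$ as a polynomial. Each row accesses $x$ in just two ways. It first reads a window $(x(y),x(\zeta y),\dots,x(\zeta^{w-1}y))$ of the Reed--Solomon encoding of $x$. From this window it derives a point in a larger field, and it reads the value of $x$ at that point. Everything else is a computation on $\polylog(n)$ bits. The whole table therefore costs two multipoint evaluations.

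A field of size $\Ot(n)$ gives windows whose entropy rate is only about $1/\log n$. This is enough for the weak source of a correlation breaker, but not for the seed of a hash function. We get the latter by condensing each window a second time, which is cheap because the window is short.

\paragraph{The obstacle in combining the rows.}
A source can fix $n/\polylog(n)$ of the windows. With $\Ot(n)$ rows we must therefore tolerate a $1/\polylog(n)$ fraction of bad rows. Majority tolerates only about $\sqrt D$ of them~\cite{Vio14}. The Ajtai--Linial function~\cite{AL93} tolerates enough but has quadratic size. The linear-time functions of Ivanov, Meka and Viola~\cite{IMV23} tolerate $D/(\log D)^{O(\log\log D)}$ bad rows, which is too few.

\paragraph{Counting empty bins.}
Resilient functions allow the bad rows to depend arbitrarily on the good ones. Correlation breakers give more than this: a good row is nearly independent of any few other rows, \emph{including bad ones}. We use this as follows. Each row votes for one of $M\approx D/\ln D$ bins, and we output the parity of the number of empty bins.

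The good rows leave about $\mu=\polylog(n)$ bins vacant. By inclusion--exclusion, the probability of each vacancy pattern is determined, up to a tiny error, by the joint distributions of small sets of rows. So a few bad rows cannot know which bins are vacant, and a bad row hits one with probability about $\mu/M$. With $Q$ bad rows, the expected number of hits is $\theta\approx Q\mu/M\ll1$. We then sum over the possible sets of $u$ hitting rows. These sets together contribute at most about $\theta^u$ times the uniform probability of any output event, which gives the multiplicative guarantee.

\subsection{Future Work}

\begin{itemize}
\item In time $\Ot(n)$ our two-source statistical error is only $1/\polylog(n)$, whereas \cite{CZ19} reach $n^{-\Omega(1)}$ in polynomial time. Can one have both?
\item Can min-entropy $O(\log n)$, as in~\cite{Li23}, be handled in nearly-linear time?
\item Our polylogarithmic factors are large, and the construction is not practical as it stands. It would be useful to reduce them.
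\end{itemize}

\section{Preliminaries}

\subsection{Notation and Model of Computation}

Logarithms are in base $2$ unless written $\ln$, and $\Ot(f)$ means $f\cdot\polylog(f)$. We write $U_m$ for a uniform $m$-bit string. We identify $\F_{2^\lambda}$ with $\B^\lambda$ by an $\F_2$-linear map. A string $x\in\B^n$ is also viewed as the polynomial $x(Y)=\sum_i x_iY^{i-1}$ over any field of characteristic $2$.

Running times refer to deterministic multi-tape Turing machines that receive the parameters as input. There is no preprocessing or advice.

\subsection{Fast Finite Field Operations}

\begin{lemma}[\cite{BM74,Sho90}, see {\cite[Chapter 10]{GG13}}]\label{lem:multi}
A representation of $\F_{2^\lambda}$ can be found in time $\poly(\lambda)$. A polynomial of degree less than $n$ over this field can be evaluated at $D$ given points in time $(n+D)\cdot\poly(\lambda,\log(n+D))$.
\end{lemma}

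A generator of $\F_q^*$ can be found in time $\Ot(q)$ by factoring $q-1$ and testing every element.

\subsection{Entropy, Extractors and Correlation Breakers}

The min-entropy of $X$ is $\minH(X)=-\log\max_x\Pr[X=x]$. An $(n,k)$-source is a random variable over $\B^n$ with min-entropy at least $k$. We write $\Delta$ for statistical distance, and $X\approx_\gamma Y$ if $\Delta(X,Y)\le\gamma$. A function $\SExt$ is a strong $(k,\eta)$-seeded extractor if $\E_u\,\Delta(\SExt(X,u),U_m)\le\eta$ for every $(n,k)$-source $X$, where the seed $u$ is uniform.

\begin{lemma}[\cite{MW97}]\label{lem:chain}
If $Y$ takes at most $2^\ell$ values, then with probability at least $1-\gamma$ over $y\sim Y$ we have $\minH(X\mid Y=y)\ge\minH(X)-\ell-\log(1/\gamma)$.
\end{lemma}

\begin{theorem}[{\cite[Theorem 1]{DR24}}]\label{thm:DR}
For every constant $\beta>0$ there is a constant $C_\beta$ such that, if $2^{C_\beta\log^*n}\log^2(n/\eta)\le k\le n$ and $\eta\ge2^{-C_\beta n^{0.1}}$, then there is a strong $(k,\eta)$-seeded extractor for $n$-bit sources with seed length at most $C_\beta\log(n/\eta)$, output length at least $(1-\beta)k$, and running time $\Ot(n)$.
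\end{theorem}

We also need a correlation breaker with advice. Polynomial bounds are enough for us, so we state the known result with a single size parameter. Much sharper bounds, in a more general setting, are stated in~\cite[Section 2.9]{LZ24}.

\begin{theorem}[\cite{CGL16}, see also \cite{CS16,LZ24}]\label{thm:CB}
There is an integer $c\ge1$ such that the following holds for all large enough integers $\Lambda$. Let $d=\Lambda^c$, $d\le N\le2^\Lambda$, and $a,r,t\le\Lambda$. There is a function $\CB\colon\B^N\times\B^d\times\B^a\to\B^r$, computable in time $\poly(N)$, with the following property.

Suppose that $(W^0,\dots,W^t)$ is independent of $(V^0,\dots,V^t)$, that $\minH(W^0)\ge d$, that $V^0$ is uniform, and that $\alpha_0\notin\{\alpha_1,\dots,\alpha_t\}$. Then $Z^j=\CB(W^j,V^j,\alpha_j)$ satisfy
\[
(Z^0,Z^1,\dots,Z^t)\approx_{2^{-\Lambda}}(U_r,Z^1,\dots,Z^t).
\]
\end{theorem}

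If $V^0$ is only $\xi$-close to uniform, the error grows by at most $2\xi$. To see this, replace $(V^0,\dots,V^t)$ by a $\xi$-close tuple whose first entry is uniform.

\section{Additional Building Blocks}

\subsection{Reed--Solomon Windows}

Let $q$ be a power of two and let $\zeta$ generate $\F_q^*$. For $x\in\B^n$ and $y\in\F_q$ define
\[
\Win_{q,w}(x,y)=\big(x(y),x(\zeta y),\dots,x(\zeta^{w-1}y)\big)\in\F_q^w .
\]
This map is $\F_2$-linear in $x$. The next lemma is a special case of the analysis in~\cite{GUV09}, and we include its short proof.

\begin{lemma}\label{lem:win}
Let $n<q$, let $2\le g\le q$ be an integer, and let $T\subseteq\F_q^w$ have size less than $g^w$. At most $q^w$ strings $x\in\B^n$ satisfy $\Win_{q,w}(x,y)\in T$ for $gwn$ or more values of $y$.
\end{lemma}

\begin{proof}
Since $|T|<g^w$, some nonzero $P\in\F_q[Z_0,\dots,Z_{w-1}]$ with individual degrees less than $g$ vanishes on $T$. For $x$ as in the statement, the polynomial $P(x(Y),x(\zeta Y),\dots,x(\zeta^{w-1}Y))$ has degree less than $gwn$ and at least $gwn$ roots. It is therefore zero.

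The polynomial $Y^{q-1}-\zeta$ is irreducible over $\F_q$. Modulo this polynomial, $Y^{q^j}\equiv\zeta^jY$, and so $x(\zeta^jY)\equiv x(Y)^{q^j}$. Hence the residue of $x$ in the field $\F_q[Y]/(Y^{q-1}-\zeta)$ is a root of $P(Z,Z^q,\dots,Z^{q^{w-1}})$. This univariate polynomial is nonzero and has degree less than $q^w$, because $g\le q$. Distinct strings have distinct residues, because $n<q$.
\end{proof}

\subsection{Hashing with an Imperfect Seed}

For $d\le\lambda$ and $s=(s_1,s_2)\in\F_{2^\lambda}^2$, let $H_s(x)$ be the first $d$ bits of $s_2\cdot x(s_1)$. This map is also $\F_2$-linear in $x$.

\begin{lemma}\label{lem:hash}
If $A$ is an $(n,\lambda)$-source and $S$ is a $(2\lambda,7\lambda/4)$-source, then
\[
\E_{s\sim S}\,\Delta(H_s(A),U_d)\le2^{\lambda/4}\sqrt{n2^{d-\lambda}} .
\]
\end{lemma}

\begin{proof}
For uniform $s$, two distinct strings collide with probability at most $2^{-d}+(n-1)2^{-\lambda}$. So the expected collision probability of $H_s(A)$ is at most $2^{-d}+n2^{-\lambda}$. A distribution on $\B^d$ with collision probability $\rho$ is within $\sqrt{2^d\rho-1}$ of uniform. By concavity, the expected distance for uniform $s$ is at most $\sqrt{n2^{d-\lambda}}$. Finally, $S$ gives each seed at most $2^{\lambda/4}$ times its uniform probability.
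\end{proof}

\section{Nearly-Linear Time Extractors for Sumset Sources}

The two halves of the construction meet in the following notion.

\begin{definition}
A random variable $Z=(Z_1,\dots,Z_D)$ with rows $Z_i\in\B^\sigma$ is \emph{$(\delta,\sigma)$-shielded} if there is a set $G\subseteq[D]$ of at least $(1-\delta)D$ \emph{good} rows such that
\[
(Z_i,Z_J)\approx_{2^{-\sigma}}(U_\sigma,Z_J)
\]
for every $i\in G$ and every $J\subseteq[D]\setminus\{i\}$ with $|J|\le\sigma$. The rows outside $G$ are \emph{bad}. Note that $J$ may contain bad rows.
\end{definition}

\subsection{Generating a Shielded Source}

\begin{theorem}\label{thm:rows}
There is a constant $C_1$ such that the following holds. Let $n\ge2$, $0<\delta\le1/2$, and let $\sigma\ge\max\{C_1,\log(n/\delta)\}$ be an integer. There are $D$ with $1/\delta\le D\le n(\sigma/\delta)^{C_1}$ and a function $\Rows\colon\B^n\to(\B^\sigma)^D$, computable in time $n(\sigma/\delta)^{C_1}$, with the following property. For every $(n,\sigma^{C_1})$-source $A$, the variable $\Rows(A+b)$ is $(\delta,\sigma)$-shielded for all but at most $2^{\sigma^{C_1}}$ strings $b$.
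\end{theorem}

\begin{proof}
With $c$ as in Theorem~\ref{thm:CB}, set
\[
\Lambda=\sigma^3,\quad d=\Lambda^c,\quad\kappa=\lceil\log(10\Lambda^3d^2/\delta)\rceil,\quad\lambda=8\kappa d,\quad K=4\Lambda\lambda,\quad w=5\Lambda\lambda .
\]
Let $q$ be the least power of two that is at least $4wn/\delta$, and put
\[
N=w\log q,\qquad q'=2^{16\kappa},\qquad D=qq' .
\]
Since $\sigma\ge\log(n/\delta)$, the quantities $\kappa$, $\log q$ and $\log D$ are $O(\sigma)$, with constants depending only on $c$. For large $\sigma$, each of $8\kappa$, $\log n$, $\log D$ and $\sigma+1$ is thus at most $\Lambda$. It follows that
\begin{equation}\label{eq:params}
d\le\lambda\le N\le5\Lambda^3d\le2^\Lambda,\qquad 2dN/\delta\le2^\kappa,\qquad D^{\sigma+1}2^{\sigma(\sigma+1)}\le2^\Lambda .
\end{equation}
Also $N=\poly(\sigma)$ and $\max\{\sigma+1,1/\delta\}\le D\le n\cdot\poly(\sigma/\delta)$.

\paragraph{Construction.}
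Index the rows by pairs $\alpha=(y,z)\in\F_q\times\F_{q'}$, written as strings of $\log D$ bits. Define the linear maps
\[
R_y(x)=\Win_{q,w}(x,y)\in\B^N,\qquad S_z(v)=\Win_{q',d}(v,z)\in\B^{2\lambda},\qquad s_\alpha(x)=S_z(R_y(x)).
\]
Let $\CB$ be the function from Theorem~\ref{thm:CB} with $r=t=\sigma$ and $a=\log D$. Row $\alpha$ of $\Rows(x)$ is
\[
Z_\alpha(x)=\CB\big(R_y(x),\,H_{s_\alpha(x)}(x),\,\alpha\big).
\]

\paragraph{One row against $\sigma$ others.}
Fix a source $A$ with $\minH(A)\ge3\Lambda N$.

\begin{claim}\label{clm:one}
Let $\alpha=(y,z)$, and let $J$ be a set of $\sigma$ other rows. Let $B$ be independent of $A$, with $\minH(R_y(B))\ge K$ and $\minH(s_\alpha(B))\ge7\lambda/4$. Then $X=A+B$ satisfies
\[
(Z_\alpha(X),Z_J(X))\approx_{5\cdot2^{-\Lambda}}(U_\sigma,Z_J(X)).
\]
\end{claim}

\begin{proof}
Write $\alpha_0=\alpha$, $J=\{\alpha_1,\dots,\alpha_\sigma\}$ and $\alpha_j=(y_j,z_j)$. Put $W^j=R_{y_j}(X)$, $s^j=s_{\alpha_j}(X)$ and $V^j=H_{s^j}(X)$.

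First fix $R_{y_j}(A)$ for all $0\le j\le\sigma$. These are at most $\Lambda N$ bits. By Lemma~\ref{lem:chain}, except with probability $2^{-\Lambda}$ we still have $\minH(A)\ge\lambda$. By linearity, $W^j$ and $s^j$ are now fixed shifts of $R_{y_j}(B)$ and $s_{\alpha_j}(B)$. So they are functions of $B$, with $\minH(W^0)\ge K$ and $\minH(s^0)\ge7\lambda/4$.

Next fix $s^j$ and $H_{s^j}(B)$ for all $j$. These are at most $\Lambda(2\lambda+d)\le3\Lambda\lambda$ bits, and they depend only on $B$. Hence $A$ and $B$ remain independent, and the distribution of $A$ does not change. Except with probability $2^{-\Lambda}$ we have $\minH(W^0)\ge K-3\Lambda\lambda-\Lambda\ge d$.

Each $V^j=H_{s^j}(A)+H_{s^j}(B)$ is now a function of $A$. So the tuple $(V^j)_j$ is independent of the tuple $(W^j)_j$. The distance of $V^0$ from uniform is $\xi=\Delta(H_{s^0}(A),U_d)$. By Lemma~\ref{lem:hash}, its expectation over the second fixing is at most
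\[
2^{(d+\log n)/2-\lambda/4}\le2^{d-2\kappa d}\le2^{-\Lambda}.
\]
Under the fixings, Theorem~\ref{thm:CB} gives error $2^{-\Lambda}+2\xi$. Averaging, and adding the two exceptional probabilities, proves the claim.
\end{proof}

\paragraph{The dangerous windows.}
A \emph{test} is a tuple $\tau=(\alpha,J,\omega,\omega')$, where $\alpha=(y,z)$ is a row, $J$ is a set of $\sigma$ other rows, and $\omega,\omega'$ are possible values of $Z_\alpha,Z_J$. By~\eqref{eq:params} there are at most $2^\Lambda$ tests. For a fixed string $b$ let
\[
\adv_\tau(b)=\Pr_A[Z_\alpha(A+b)=\omega,\ Z_J(A+b)=\omega']-2^{-\sigma}\Pr_A[Z_J(A+b)=\omega'],
\]
and let
\[
\Omega_\tau=\{R_y(b):b\in\B^n,\ \adv_\tau(b)>5\cdot2^{-\Lambda}\}.
\]
Call $u\in\B^{2\lambda}$ \emph{$\tau$-heavy} if at least $2^K$ elements $v\in\Omega_\tau$ have $S_z(v)=u$.

There are fewer than $2^{7\lambda/4}$ $\tau$-heavy values. Suppose otherwise. Pick a uniform heavy $u$, then a uniform $v\in\Omega_\tau$ with $S_z(v)=u$. Let $B$ be a string witnessing $v\in\Omega_\tau$. Then $R_y(B)=v$ has min-entropy at least $K$, and $s_\alpha(B)=u$ has min-entropy at least $7\lambda/4$. Claim~\ref{clm:one} gives $\E\adv_\tau(B)\le5\cdot2^{-\Lambda}$, which contradicts the choice of $B$.

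Define three sets, which depend on $A$ but not on $b$.
\begin{itemize}
\item $T_1\subseteq\B^{2\lambda}$ consists of the values that are $\tau$-heavy for some $\tau$. Since $\Lambda\le\lambda/8$,
\[
|T_1|<2^{\Lambda+7\lambda/4}\le2^{15\lambda/8}=(2^{15\kappa})^d .
\]
\item $T_2\subseteq\B^N$ consists of the $v$ for which there is a test $\tau$, with row $(y,z)$, such that $v\in\Omega_\tau$ and $S_z(v)$ is not $\tau$-heavy. Then $|T_2|\le2^{\Lambda+2\lambda+K}$.
\item $T_3\subseteq\B^N$ consists of the $v$ with $S_z(v)\in T_1$ for at least $\delta q'/2$ values of $z$. By~\eqref{eq:params}, $N<q'$ and $2^{15\kappa}dN\le\delta q'/2$. So Lemma~\ref{lem:win}, with $g=2^{15\kappa}$, gives $|T_3|\le(q')^d=2^{2\lambda}$.
\end{itemize}
Thus $|T_2\cup T_3|\le2^{\Lambda+2\lambda+K+1}<2^w$. Apply Lemma~\ref{lem:win} again, over $\F_q$ and with $g=2$. All but at most $q^w=2^N$ strings $b$ have $R_y(b)\in T_2\cup T_3$ for fewer than $2wn\le\delta q/2$ values of $y$.

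\paragraph{The good rows.}
Fix such a $b$. Declare $\alpha=(y,z)$ good if $R_y(b)\notin T_2\cup T_3$ and $s_\alpha(b)\notin T_1$. At most a $\delta$ fraction of the rows are not good.

Let $\tau$ be a test whose row $\alpha=(y,z)$ is good. If $\adv_\tau(b)>5\cdot2^{-\Lambda}$, then $R_y(b)\in\Omega_\tau$. In that case either $s_\alpha(b)$ is $\tau$-heavy and lies in $T_1$, or $R_y(b)\in T_2$. Both are impossible, so $\adv_\tau(b)\le5\cdot2^{-\Lambda}$. Summing the positive parts of $\adv_\tau(b)$ over $\omega,\omega'$, we get for the input $A+b$ that
\[
\Delta\big((Z_\alpha,Z_J),(U_\sigma,Z_J)\big)\le2^{\sigma(\sigma+1)}\cdot5\cdot2^{-\Lambda}\le2^{-\sigma}.
\]
Smaller sets $J$ follow by taking marginals. So $\Rows(A+b)$ is $(\delta,\sigma)$-shielded.

\paragraph{Time complexity.}
Constructing the three fields, and generators of $\F_q^*$ and $\F_{q'}^*$, takes time $D\cdot\poly(\sigma)$. One multipoint evaluation gives $x(0)$ and the list $x(1),x(\zeta),\dots,x(\zeta^{q-2})$. The windows $R_y(x)$ for $y\ne0$ are the cyclic runs of length $w$ in this list, and $R_0(x)$ repeats $x(0)$. Each seed $s_\alpha(x)$ is computed from its window in time $\poly(\sigma)$.

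A second multipoint evaluation, over $\F_{2^\lambda}$, evaluates $x$ at the first halves of all $D$ seeds. This gives all the values $H_{s_\alpha(x)}(x)$. Each call to $\CB$ takes time $\poly(\sigma)$. By Lemma~\ref{lem:multi}, the total time is $D\cdot\poly(\sigma)$. Taking $C_1$ large enough completes the proof.
\end{proof}

\subsection{Extracting by Counting Empty Bins}

\begin{theorem}\label{thm:bins}
There is a constant $C_2$ such that the following holds. Let $m$ be a power of two, $0<\eps\le1/2$, let $h\ge\log(10m/\eps)$ be an integer, and put $\mu=16mh$. Suppose that $D\ge2$ and
\[
\frac1D\le\delta\le\frac{\eps}{C_2\,\mu^2\log D},\qquad\sigma\ge C_2\,\mu\log^3D .
\]
There is a function $\Par\colon(\B^\sigma)^D\to\B^m$, computable in time $D\cdot\poly(\sigma)$, such that $\Par(Z)$ is $(\eps,4\cdot2^{-h})$-uniform for every $(\delta,\sigma)$-shielded $Z$.
\end{theorem}

\begin{proof}
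Put $a=\lceil\log(2D)\rceil$. Let $M$ be the largest power of two with $M\ln(M/\mu)\le D$, and let $D'=\lceil M\ln(M/\mu)\rceil\le D$. Since $D\ge C_2\mu^2$, we have $M\le D$. Maximality gives $D<2M\ln(2M/\mu)\le2aM$. Together with the hypotheses, for large $C_2$ this yields
\begin{equation}\label{eq:M}
\frac{144\mu^2}{M}\le\frac{\eps}{10},\qquad\delta D\le\frac{\eps M}{20\mu},\qquad\frac{D'}{M}\le\ln M\le a .
\end{equation}
In particular, $2m$ divides $M$.

\paragraph{Construction.}
Only the first $D'$ rows are used. Row $i$ \emph{votes} for the bin $P_i\in\{0,\dots,M-1\}$ given by its first $\log M$ bits. For a set $S$ of bins, define $\varphi(S)\in\B^m$ by
\[
\varphi(S)_i=\big|\{j\in S:j\equiv i\pmod{2m}\}\big|\bmod2,\qquad0\le i<m .
\]
The output $\Par(Z)$ is $\varphi(\mathcal E)$, where $\mathcal E$ is the set of bins that receive no vote. Sorting the votes computes it in time $D\cdot\poly(\sigma)$.

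\paragraph{The ideal experiment.}
Let $Q\le\delta D$ be the number of bad rows among the first $D'$. Call a bin \emph{vacant} if no good row votes for it, and let $\cV\supseteq\mathcal E$ be the set of vacant bins.

In the \emph{ideal experiment}, the bad rows have the same joint distribution as in $Z$, while the good rows are uniform and independent of each other and of the bad rows. We write $\Pr^*$ for probabilities in this experiment. Replacing good rows by uniform strings one at a time shows that every event $F$ determined by at most $\sigma$ rows satisfies
\begin{equation}\label{eq:local}
|\Pr[F]-{\Pr}^*[F]|\le\sigma2^{-\sigma}.
\end{equation}

In the ideal experiment a given bin is vacant with probability $p=(1-1/M)^{D'-Q}$. Any $u$ given bins are all vacant with probability $(1-u/M)^{D'-Q}\le p^u$. By~\eqref{eq:M} we have $Q\le M/2$, so $p\le e^{-(D'-Q)/M}\le2\mu/M$. Also
\[
\frac{D'}{M-1}\le\ln(M/\mu)+\frac{1+\ln M}{M-1}\le\ln(2M/\mu),
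\]
so $p\ge e^{-D'/(M-1)}\ge\mu/(2M)$. Hence
\begin{equation}\label{eq:p}
\mu/2\le Mp\le2\mu,\qquad\theta:=Qp\le\eps/10 .
\end{equation}

\paragraph{Transferring vacancy patterns.}
The set $\cV$ depends on all the good rows. The next claim shows that it nevertheless behaves as in the ideal experiment, jointly with any few bad rows. Put $r=15\mu a$.

\begin{claim}\label{clm:transfer}
Let $S$ be a set of at most $r$ bins, and let $F$ be an event determined by at most $r$ rows. Then
\[
\big|\Pr[\cV=S,\,F]-{\Pr}^*[\cV=S,\,F]\big|\le3\cdot2^{-r}.
\]
\end{claim}

\begin{proof}
We use the Bonferroni inequalities. For events $E_i$, with $E_I=\bigcap_{i\in I}E_i$, and for any $\ell\ge1$, the following holds pointwise:
\begin{equation}\label{eq:bonf}
\Big|\mathbf 1[\text{no }E_i\text{ occurs}]-\sum_{|I|<\ell}(-1)^{|I|}\mathbf 1[E_I]\Big|\le\sum_{|I|=\ell}\mathbf 1[E_I].
\end{equation}
It remains true after multiplying both sides by the indicator of another event. Suppose that each term in the two sums has real and ideal expectations differing by at most $\gamma$. Then the real and ideal probabilities of the event being expanded differ by at most twice the ideal expectation of the right-hand side, plus $\gamma$ times the number of terms.

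\emph{Step 1.} Let $S'$ be a set of at most $2r$ bins, and consider the event that $S'\subseteq\cV$ and $F$ holds. Apply~\eqref{eq:bonf} with $\ell=11ra$ to the events $\{P_i\in S'\}$ for good $i$, and multiply by $\mathbf 1[F]$. There are at most $(D+1)^\ell\le2^{a\ell}$ terms, and each depends on at most $\ell+r$ rows. For large $C_2$ we have $\sigma\ge4a\ell$, so~\eqref{eq:local} applies with $\sigma2^{-\sigma}\le2^{-2a\ell}$. The ideal expectation of the right-hand side is at most
\[
\binom{D'}{\ell}\Big(\frac{2r}{M}\Big)^\ell\le\Big(\frac{2erD'}{\ell M}\Big)^\ell\le\Big(\frac{2e}{11}\Big)^\ell\le2^{-\ell}.
\]
Therefore $|\Pr[S'\subseteq\cV,\,F]-\Pr^*[S'\subseteq\cV,\,F]|\le3\cdot2^{-\ell}$.

\emph{Step 2.} Apply~\eqref{eq:bonf} at level $r$ to the events $\{j\in\cV\}$ for $j\notin S$, and multiply by $\mathbf 1[S\subseteq\cV,\,F]$. There are at most $(M+1)^r\le2^{ar}$ terms, each of the form treated in Step 1. The ideal expectation of the right-hand side is at most
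\[
\binom Mr p^r\le(2e\mu/r)^r\le2^{-r}.
\]
The total difference is at most $2\cdot2^{-r}+3\cdot2^{ar-\ell}\le3\cdot2^{-r}$.
\end{proof}

\paragraph{Bounding the probability of an output event.}
Fix $T\subseteq\B^m$. Let $\cS$ be the family of sets $S$ of bins with $\mu/4\le|S|\le12\mu$. For a set $I$ of bad rows, let $P_I$ be the set of their votes. Say that $I$ \emph{hits} $S$ if these votes are distinct and all lie in $S$.

Suppose that $\cV=S$. Each bin of $S\setminus\mathcal E$ receives a vote from some bad row. So either some $I$ of size $h$ hits $S$, or some $I$ of size less than $h$ hits $S$ and has $\mathcal E=S\setminus P_I$. Hence $\Pr[\Par(Z)\in T]\le\Sigma_1+\Sigma_2+\Sigma_3$, where
\begin{align*}
\Sigma_1&=1-\sum_{S\in\cS}\Pr[\cV=S],\\
\Sigma_2&=\sum_{|I|=h}\ \sum_{S\in\cS}\Pr[\cV=S,\ I\text{ hits }S],\\
\Sigma_3&=\sum_{|I|<h}\ \sum_{S\in\cS}\Pr[\cV=S,\ I\text{ hits }S,\ \varphi(S\setminus P_I)\in T].
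\end{align*}
Claim~\ref{clm:transfer} applies to every probability here, and there are at most $2\cdot2^{a(h+12\mu)}\le2^{13\mu a+1}$ of them. Replacing $\Pr$ by $\Pr^*$ therefore changes the total by at most $6\cdot2^{-2\mu a}\le2^{-h}$. We bound the resulting ideal sums $\Sigma_1^*,\Sigma_2^*,\Sigma_3^*$ in turn.

\emph{The first sum.} In the ideal experiment the vacancy indicators are negatively associated, so the Chernoff bound applies to $|\cV|$~\cite{DuR98}. By~\eqref{eq:p}, $\Pr^*[|\cV|<\mu/4]\le e^{-\mu/16}\le2^{-h}$. Also
\[
{\Pr}^*[|\cV|\ge12\mu]\le\binom{M}{12\mu}p^{12\mu}\le(e/6)^{12\mu}\le2^{-h}.
\]
Thus $\Sigma_1^*\le2\cdot2^{-h}$.

\emph{The second sum.} The bad votes are independent of $\cV$, so each $I$ contributes at most $p^h$. Thus $\Sigma_2^*\le Q^hp^h=\theta^h\le2^{-h}$.

\emph{The third sum.} Fix $I$ of size $u<h$, and condition on its votes, which we may assume form a set $R$ of size $u$. The event $R\subseteq\cV$ has probability at most $p^u$. Condition also on this event and on $|\cV|=v$, where $\mu/4\le v\le12\mu$. By symmetry among the bins, $\cV\setminus R$ is then a uniform set of $\nu=v-u\ge3mh$ bins outside $R$.

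Compare this set with $\nu$ independent uniform bins $j_1,\dots,j_\nu$. They are distinct and avoid $R$ with probability at least $1-v^2/M\ge1-\eps/10$, by~\eqref{eq:M}. Conditioned on that event, they form a set distributed like $\cV\setminus R$, and $\varphi$ of this set equals $\sum_i\varphi(\{j_i\})$.

For $\chi\in\B^m$ of Hamming weight $|\chi|$ and a uniform bin $j$, we have $\E(-1)^{\langle\chi,\varphi(\{j\})\rangle}=1-|\chi|/m$. By Fourier inversion, the unconditioned sum $\sum_i\varphi(\{j_i\})$ takes any given value with probability at most
\[
2^{-m}\sum_{\chi\in\B^m}\Big(1-\frac{|\chi|}{m}\Big)^\nu\le2^{-m}\big(1+e^{-\nu/m}\big)^m\le2^{-m}\exp(me^{-3h})\le2^{-m}e^{\eps/10}.
\]
There are at most $Q^u$ sets $I$ of size $u$, so
\[
\Sigma_3^*\le\sum_{u\ge0}\theta^u\cdot\frac{e^{\eps/10}}{1-\eps/10}\cdot\frac{|T|}{2^m}\le\frac{e^{\eps/10}}{(1-\eps/10)^2}\cdot\frac{|T|}{2^m}\le(1+\eps)\frac{|T|}{2^m}.
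\]
Adding the three bounds and the transfer error gives $\Pr[\Par(Z)\in T]\le(1+\eps)|T|/2^m+4\cdot2^{-h}$.
\end{proof}

\subsection{Combining the Two Steps}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
We may assume that $n$ exceeds any fixed constant. Otherwise $L^C>n$ for large $C$, and the statement is vacuous. Discarding output bits preserves $(\eps,\eta)$-uniformity, so we may round $m$ up to a power of two, which keeps $m=O(L)$. Set
\[
h=\lceil\log(10m/\eta)\rceil,\qquad\sigma=L^6,\qquad\delta=\eps/\sigma .
\]
Since $\eta\le\eps$, we have $\sigma\ge\log(n/\delta)$. Theorem~\ref{thm:rows} thus gives a map $\Rows$ with $D\ge1/\delta$ and $\log D=O(L)$.

Now $\mu=16mh=O(L^2)$, so both $\mu^2\log D$ and $\mu\log^3D$ are $O(L^5)$. As $L$ is large, the hypotheses of Theorem~\ref{thm:bins} hold. Moreover, $4\cdot2^{-h}\le\eta$. Define
\[
\Ext(x)=\Par(\Rows(x)).
\]
For every $(n,\sigma^{C_1})$-source $A$, the output $\Ext(A+b)$ is $(\eps,\eta)$-uniform for all but at most $2^{\sigma^{C_1}}$ strings $b$. The running time is $n\cdot\poly(\sigma/\delta)=n\cdot\poly(L/\eps)$.

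For the last sentence of the theorem, $B$ lands in the exceptional set with probability at most $\eta$.
\end{proof}

\section{Long Outputs, Three Sources and Ramsey Graphs}

For the first two proofs, put $\eta'=\eta/5$. Let $\SExt\colon\B^n\times\B^{m_0}\to\B^m$ be the strong $(k,\eta')$-seeded extractor of Theorem~\ref{thm:DR}, so that $m\ge(1-\beta)k$ and $m_0=O(\log(n/\eta))$. The hypotheses of that theorem follow from $\log^C(n/\eta)\le k\le n$ when $C$ is large enough in terms of $\beta$.

Let $\Ext\colon\B^{2n}\to\B^{m_0}$ be the function of Theorem~\ref{thm:sum} with errors $\eps$ and $\eta'$. For it, $L=O(\log(n/\eta))$. So for large $C$, the value $k$ meets both entropy requirements of Theorem~\ref{thm:sum}.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Define $\TExt(x,y)=\SExt(x,\Ext(x,y))$, which has the stated running time. Apply Theorem~\ref{thm:sum} with $A=(0^n,Y)$ and $b=(x,0^n)$. Except with probability $\eta'$ over $x\sim X$, the seed $\Ext(x,Y)$ is $(\eps,\eta')$-uniform. For each such $x$, apply this guarantee to the set of seeds $\{u:\SExt(x,u)\in T\}$. Averaging over $x$ gives
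\begin{align*}
\Pr[\TExt(X,Y)\in T]&\le2\eta'+(1+\eps)\Pr[\SExt(X,U_{m_0})\in T]\\
&\le2\eta'+(1+\eps)\Big(\frac{|T|}{2^m}+\eta'\Big)\le(1+\eps)\frac{|T|}{2^m}+\eta .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Take $\eps=1/2$. On sources $X_1,X_2,X_3$, output $\SExt(X_3,W)$, where $W=\Ext(X_1,X_2)$. The seed $W$ is $(1/2,2\eta')$-uniform and independent of $X_3$. Let $\xi(u)=\Delta(\SExt(X_3,u),U_m)$, so that $\E\,\xi(U_{m_0})\le\eta'$. The error is at most
\[
\E\,\xi(W)=\int_0^1\Pr[\xi(W)>t]\,dt\le\tfrac32\,\E\,\xi(U_{m_0})+2\eta'\le\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
Use Theorem~\ref{thm:sum} on $n$-bit inputs, with $m=1$ and $\eps=\eta=1/8$. Join distinct $x,y\in\F_2^n$ when $\Ext(x+y)=1$. This test takes time $\Ot(n)$.

Let $A$ and $B$ be independent and uniform on a set of size $2^k$, for a large enough $k=\polylog(n)$. Then $\Ext(A+B)$ takes each value with probability at most $9/16+1/4=13/16$. If the set were a clique or an independent set, one value would have probability at least $1-2^{-k}$, a contradiction.
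\end{proof}

\end{document}
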